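\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\HH}{\mathbf H}
\newcommand{\n}{\mathbf n}
\newcommand{\F}{\mathcal F}
\newcommand{\Hd}{\mathcal H}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\epsilon}
\newcommand{\rd}{\,{\rm d}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Capillary submanifolds with a wetting film}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We develop a variational theory of capillarity for submanifolds of any dimension and co-dimension. The wetting energy is the weighted area of a film which lies in the wall and spans the boundary of the submanifold. Minimizers mod $2$ exist, satisfy Young's law, and are smooth up to the contact line outside a set of co-dimension two. This bound is optimal. For two-dimensional surfaces we classify the minimizing cones and show that the contact line is smooth everywhere, in every co-dimension. The main tool is an Allard-type theorem for $m$-dimensional varifolds with a film, which assumes only a density bound and mean curvature in $L^p$, $p>m$.

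\medskip
\noindent{\bf MSC 2020:} 49Q15, 49Q20, 53A10\\
{\bf Keywords:} capillarity, varifold, flat chain, Young's law, boundary regularity
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the existence and boundary regularity of minimal submanifolds that meet the wall $S=\partial\Om$ of a container $\Om\subset\R^{n+1}$ at a given angle $\beta$. In co-dimension $1$ they are found as critical points of the Gauss free energy
\begin{equation}\label{gauss}
\Hd^n(\partial E\cap\Om)+\int_{\partial E\cap S}\cos\beta\rd\Hd^n,\qquad E\subset\Om,
\end{equation}
whose second term is the \emph{wetting energy}. The regularity of minimizers is due to Taylor \cite{Tay} and De Philippis--Maggi \cite{DPM}, with improved bounds on the singular set in \cite{CEL,WZ26}. Allard-type theorems were proved by De Masi--Edelen--Gasparetto--Li \cite{DEGL} and Gaoming Wang \cite{Wan}.

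Guofang Wang and Xuwen Zhang \cite{WZ25} introduced a class $\mathbf V^m_\beta(\Om)$ of $m$-varifolds with capillary boundary in any co-dimension. Their definition is not variational, and they point out that no suitable wetting energy is available when $m<n$. They also ask for an Allard-type theorem in any co-dimension, with mean curvature in $L^p$, $p>m$. One difficulty is common to both issues: the angle is a single boundary condition for a system of $n+1-m$ equations.

We take as wetting energy the weighted area of an $m$-dimensional \emph{film} in $S$ which spans the boundary of the submanifold. The film pulls on the contact line with force $\cos\beta$. This produces the prescribed angle, and it also supplies the missing boundary conditions.

Throughout, $2\le m\le n$, and $\Om$ is a bounded domain of class $C^2$ with inner unit normal $\nu^S$. The function $\beta\in C^1(S)$ takes values in a compact interval $I\subset(0,\frac\pi2)$. Obtuse angles give nothing new, since $\mathbf V^m_\beta=\mathbf V^m_{\pi-\beta}$. We also allow $\Om$ to be a half-space and $\beta$ a constant.

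\begin{definition}[Free energy]
Put $a=1$ in $\Om$ and $a=\cos\beta$ on $S$. For a rectifiable $m$-chain $T$ in $\overline\Om$, with coefficients in $\mathbb Z_2$ or $\mathbb Z$, let
\[
\F(T)=\int a\rd\|T\|.
\]
We call $T$ \emph{minimizing} in an open set $O$ if $\partial T=0$ in $O$ and $\F(T)\le\F(T+\partial R)$ for every $(m+1)$-chain $R$ with compact support in $O\cap\overline\Om$. The energies are compared on a bounded neighborhood of $\spt R$.
\end{definition}

For $m=n$ and $T=\partial E$ this is \eqref{gauss}. The corresponding stationary objects are as follows.

\begin{definition}[Wetting pair]\label{def:pair}
Let $V,W$ be integral $m$-varifolds in $O$, with $\mu_V$ concentrated on $\Om$ and $\mu_W$ on $S$. Put $U=V+\cos\beta\,W$ and $\mu=\mu_U$. We call $(V,W)$ a \emph{wetting pair} if
\begin{enumerate}
\item[(i)] there is $\HH\in L^1_{\rm loc}(\mu)$ with $\delta U(\varphi)=-\int\langle\HH,\varphi\rangle\rd\mu$ for all $\varphi\in C^1_c(O,\R^{n+1})$ tangent to $S$;
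\item[(ii)] the chain mod $2$ associated with $V+W$ has no boundary in $O$.
\end{enumerate}
Its \emph{contact set} is $Z=S\cap\spt\mu_V$. A point of $Z$ is \emph{regular} if, near it, $V$ and $W$ are induced with multiplicity one by embedded $C^{1,\alpha}$-submanifolds $\Sigma,\Sigma'$ with common boundary $Z$, whose inner co-normals satisfy \emph{Young's law}
\begin{equation}\label{young}
\n_\Sigma=\sin\beta\,\nu^S-\cos\beta\,\n_{\Sigma'}.
\end{equation}
The remaining points form the relatively closed set $Z_{\rm sing}$.
\end{definition}

A minimizing chain $T$ gives a wetting pair, with $V$ induced by $T\llcorner\Om$ and $W$ by $T\llcorner S$.

\subsection{Main results}

\subsubsection{Existence and regularity of minimizers}

\begin{theorem}[Optimal regularity]\label{thm:main}
Let $S$ and $\beta$ be smooth. Every $(m-1)$-cycle mod $2$ which bounds a chain of finite mass in the bounded container $\overline\Om$ bounds one of least energy $\F$. Moreover, if $T$ is a minimizing chain mod $2$ in $O$, the following hold in $O$.
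\begin{enumerate}
\item[(i)] $\dim_\Hd Z_{\rm sing}\le m-2$. Near every regular contact point, $\Sigma$ and $\Sigma'$ are smooth up to the boundary. The set $\spt T\setminus Z$ is a smooth submanifold outside a closed set of dimension at most $m-2$.
\item[(ii)] If $n\le m+1$, then $\dim_\Hd Z_{\rm sing}\le m-3$, and $Z_{\rm sing}=\emptyset$ when $m=2$. For every $n\ge m+2$ and every constant angle, the bound $m-2$ is attained in the half-space.
\item[(iii)] $\Hd^{m-1}\llcorner Z$ is locally finite, and for all $\varphi\in C_c^1(O,\R^{n+1})$,
\[
\delta V(\varphi)=-\int_Z\langle\n_\Sigma,\varphi\rangle\rd\Hd^{m-1}.
\]
\end{enumerate}
\end{theorem}

By (iii), $V$ is in $O$ a varifold with capillary boundary in the sense of \cite{WZ25}, with the multiplicity one rectifiable boundary varifold $\Hd^{m-1}\llcorner Z\otimes\delta_{T_x\Sigma}$. Example \ref{ex:contact} shows that minimizers with $Z\ne\emptyset$ exist in every container.

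For surfaces, the contact line has no singularities at all.

\begin{theorem}[Two-dimensional minimizers]\label{thm:2d}
In Theorem \ref{thm:main} let $m=2$, with $n$ arbitrary. Then $Z$ is a smooth embedded curve. Near $Z$, the set $\spt\mu_V$ is a smooth embedded minimal surface with boundary $Z$, which meets $S$ at the angle $\beta$.

The set $Z_{\rm sing}$ is discrete. Near $x\in Z_{\rm sing}$ we have $T=T_0+\dots+T_k$, where $x$ is a regular contact point of $T_0$, and $T_1,\dots,T_k$ are smooth disks in $S$. These sheets meet only at $x$. The tangent planes at $x$ of the disks and of the film of $T_0$ are mutually orthogonal.
\end{theorem}

\subsubsection{Allard-type regularity}
Both theorems rest on a statement which does not use minimality. Fix $p\in(m,\infty)$. Let $\kappa\ge0$ be such that $|\nabla\beta|\le\kappa$ and $S$ satisfies the interior and exterior ball conditions with radius $1/\kappa$. Put
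\[
\Lambda(x,\rho)=\rho^{1-\frac mp}\|\HH\|_{L^p(\mu\llcorner B_\rho(x))}+\kappa\rho .
\]

\begin{theorem}[Allard-type regularity]\label{thm:allard}
For $0<\alpha<\frac12(1-\frac mp)$ there is $\ep=\ep(m,n,p,I,\alpha)>0$ with the following property. Let $(V,W)$ be a wetting pair in $B_\rho(x_0)$ such that
\begin{equation}\label{hyp}
x_0\in Z,\qquad\Lambda(x_0,\rho)\le\ep,\qquad\frac{\mu(B_\rho(x_0))}{\omega_m\rho^m}\le\frac{1+\cos\beta(x_0)}2+\ep .
\end{equation}
Then every point of $Z\cap B_{\ep\rho}(x_0)$ is regular, with exponent $\alpha$.
\end{theorem}

No closeness to a half-plane is assumed, and there is no hypothesis on the boundary measure. The parity condition in Definition \ref{def:pair} cannot be omitted: a half-plane orthogonal to the wall, with $W=0$, is stationary and has density $\frac12$.

\subsection{Comparison with earlier work}
Theorem \ref{thm:allard} answers the question of \cite{WZ25} for varifolds which carry a film. It makes no claim about the rest of $\mathbf V_\beta^m(\Om)$. For $m=n$, Theorems \ref{thm:main} and \ref{thm:2d} are contained in the works quoted above, and \cite{WZ26} gives the better bound $n-5$. They are new for $m<n$.

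The weighted area $\F$ appears in Cavallotto's study of sliding minimal sets and their cones \cite{Cav}. A parametric existence theory for disks with a contact angle in higher co-dimension is given by Gao--Zhu \cite{GZ}. For $\beta\equiv\frac\pi2$ the film disappears, and the Allard-type theorem is that of Gr\"uter--Jost \cite{GJ}.

Several ideas in the proofs come from elsewhere. In co-dimension $1$, it was found in \cite{DEGL} that density below one prevents $V$ from collapsing onto the wall. Our blow-up scheme, and the test fields in Steps 2 and 4 of Proposition \ref{prop:decay}, follow Simon \cite{Sim93}. We replace his estimates at points of high density by a calibration inequality on one-dimensional slices. The classification of two-dimensional cones uses Morgan's interior theorem \cite{Mor}.

For integer coefficients we obtain less. Outside a set of dimension $m-2$, every contact point has a tangent cone obeying Young's law, and the point is regular if that cone has multiplicity one (Proposition \ref{prop:strata}). The following question remains open.

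\medskip
\emph{Does the bound $m-2$ hold for minimizing integral currents, if regular points are allowed to have higher multiplicity?}

\subsection{Brief outline of the paper}
Section \ref{sec:2} fixes notation and recalls known results. In Section \ref{sec:3} we prove compactness for wetting pairs and find the cones of least density. Section \ref{sec:4} proves Theorem \ref{thm:allard}, and Section \ref{sec:5} applies it to minimizers. In Section \ref{sec:6} we classify two-dimensional minimizing cones and complete the proofs of Theorems \ref{thm:main} and \ref{thm:2d}.

\section{Preliminaries}\label{sec:2}

We use the following conventions.
\begin{itemize}
\item Balls are open. A \emph{wall ball} is a ball centered on $S$.
\item $d$ is the distance to $S$ in $\overline\Om$, and $\bar q$ is the point of $S$ nearest to $q$. We have $|\nabla^2d|\le C\kappa$ where $\kappa d\le\frac12$.
\item A plane $P$ is identified with the orthogonal projection onto it.
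\item Constants $C$ depend on $m,n,p,I$, and on the fixed parameters of the statement being proved. We always work in balls where $\Lambda$ is smaller than such a constant.
\item Truncations such as $\min\{d,\ell\}$ in test fields are understood through smooth approximation.
\end{itemize}

\subsection{Varifolds and chains}
General references are \cite{Fed69,Sim83}. We need three theorems.
\begin{enumerate}
\item[(F1)] Integral varifolds with locally bounded masses and first variations subconverge to an integral varifold \cite{All}. If their associated chains mod $2$ are cycles, so is that of the limit \cite{Whi09}.
\item[(F2)] Suppose integral varifolds with $\|\HH_j\|_{L^p}\to0$ converge in an open set to a plane $P$ of multiplicity one. Then on compact subsets they are eventually multiplicity one graphs over $P$, with $C^{1,1-m/p}$-norm at most a constant times $\|\dist(\cdot,P)\|_{L^2}+\|\HH_j\|_{L^p}$ \cite{All}.
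\item[(F3)] A locally area-minimizing $m$-cycle mod $2$ in a smooth Riemannian manifold is smooth outside a closed set of dimension at most $m-2$ \cite{Fed70}.
\end{enumerate}
The interior monotonicity formula gives, for $q\in\Om\cap\spt\mu_V$ and $h\le d(q)$,
\begin{equation}\label{lower}
\mu_V(B_h(q))\ge\tfrac12\omega_mh^m .
\end{equation}

\subsection{Monotonicity and flattening}
By Definition \ref{def:pair}(i), $U$ is a free boundary varifold. The monotonicity inequality of \cite{GJ,DeM} therefore gives, for $x\in S$, $\sigma<\rho$ and $\Lambda=\Lambda(x,\rho)$,
\begin{equation}\label{mono}
\Big(\frac{\mu(B_\sigma(x))}{\sigma^m}\Big)^{\frac1p}\le(1+C\Lambda)\Big(\frac{\mu(B_\rho(x))}{\rho^m}\Big)^{\frac1p}+C\Lambda .
\end{equation}
Thus the density $\Theta(\mu,\cdot)$ exists and is upper semicontinuous on $S$.

In a half-space with $\HH=0$, the sum of $U$ and its mirror image is stationary. Hence $U$ is a cone if its mass ratios at $0\in S$ are constant. For a cone, every wall ball has mass ratio at most $\Theta(\mu,0)$. The points of $S$ with density $\Theta(\mu,0)$ form a subspace, the \emph{spine}, and $U$ is invariant under translations along it.

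Suppose $0\in S$ and $\nu^S(0)=e_{n+1}$. Locally $S$ is the graph of a function $\psi$. The \emph{flattening map} $\Phi(x)=x-\psi(x_1,\dots,x_n)e_{n+1}$ satisfies $\|\Phi-{\rm id}\|_{C^2}\le C\kappa$ on a ball $B$ of fixed radius. If $\varphi$ is tangent to $\{x_{n+1}=0\}$, then $(D\Phi)^{-1}\varphi\circ\Phi$ is tangent to $S$. Testing with it gives
\begin{equation}\label{flat}
\big|\delta\big(\Phi_\#V+\cos\beta(0)\,\Phi_\#W\big)(\varphi)\big|\le C\|\varphi\|_{C^1}\int_B(\kappa+|\HH|)\rd\mu
\end{equation}
for such $\varphi$ with compact support in $\Phi(B)$.

\subsection{Young cones}\label{sec:cone}
For $\theta\in I$ write $c=\cos\theta$ and $s=\sin\theta$. In the half-space $\{h\ge0\}$ we use the coordinates
\[
x=(y,\xi),\qquad y\in\R^{m-1},\qquad\xi=(t,z,h)\in\R\times\R^{n-m}\times\R,\qquad r=|\xi| .
\]
Vectors parallel to the wall are called \emph{horizontal}. Put
\[
\n_1=ce_t+se_h,\qquad\n_2=-e_t,\qquad\Pi_i=\{(y,\rho\,\n_i):\rho\ge0\},
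\]
and let $P_i$ be the plane containing $\Pi_i$. The pair $(|\Pi_1|,|\Pi_2|)$ is a wetting pair with $\HH=0$ and density $\frac{1+c}2$. Its images under rigid motions are called \emph{Young cones}. We identify a Young cone with its support $\C$, and call the common boundary of its half-planes the \emph{axis}.

\section{Varifolds with a wetting film}\label{sec:3}

\subsection{Basic properties}
In a limit, $V$ might collapse onto the wall, where it would carry the wrong weight. The following property excludes this. We say that a pair is \emph{non-concentrating} in a wall ball $B$, with constant $N$, if
\begin{equation}\label{N}
\mu_V\big(B_{\sigma/2}(x)\cap\{d<\ell\}\big)\le N\ell\Big(\frac{\mu_V(B_\sigma(x))}\sigma+\int_{B_\sigma(x)}|\HH|\rd\mu_V\Big)
\end{equation}
for all wall balls $B_\sigma(x)\subset B$ and all $\ell>0$.

\begin{lemma}\label{lem:N}
Let $\delta>0$. Suppose that $\mu(B_\sigma(x))\le(1-\delta)\omega_m\sigma^m$ for all wall balls in $B$, and that $\Lambda$ is small in $B$, depending on $\delta$. Then the pair is non-concentrating in $B$, with $N=N(m,n,p,I,\delta)$.
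\end{lemma}

\begin{proof}
{\bf Claim.} There is $L\ge2$ such that
\begin{equation}\label{tiltlow}
\int_{B_{Lh}(\bar q)}|P\nabla d|^2\rd V\ge h^m/L
\end{equation}
whenever $q\in\Om\cap\spt\mu_V$, $h=d(q)$, $B_{Lh}(\bar q)\subset B$ and $\Lambda(\bar q,Lh)\le1/L$.

Otherwise take counterexamples with $L\to\infty$, normalized so that $\bar q=0$ and $q=e_{n+1}$. In the open half-space the varifolds $V$ subconverge to a stationary varifold $V_\infty$. It satisfies $Pe_{n+1}=0$ almost everywhere, has density at least $1$ at $e_{n+1}$, and has mass at most $(1-\delta)\omega_mR^m$ in every $B_R(0)$.

Choose $\chi\in C_c^\infty((0,\infty),[0,1])$ equal to $1$ near $1$. Since $Pe_{n+1}=0$, the varifold $\chi(x_{n+1})V_\infty$ is stationary in $\R^{n+1}$. Its mass in $B_R(e_{n+1})$ is therefore at least $\omega_mR^m$. This is a contradiction for large $R$, and the claim follows.

With $N\ge20L$, inequality \eqref{N} is trivial for $\ell\ge\sigma/(20L)$. For smaller $\ell$ let
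\[
A=\spt\mu_V\cap B_{\sigma/2}(x)\cap\{\ell/2\le d<\ell\}.
\]
Choose a maximal family of points $q_i\in A$ for which the balls $B_{L\ell}(\bar q_i)$ are disjoint. The balls $B_{3L\ell}(\bar q_i)$ cover $A$, and each has mass at most $C\ell^m$. By \eqref{tiltlow},
\[
\mu_V(A)\le C\int_{B_{3\sigma/4}(x)\cap\{d<L\ell\}}|P\nabla d|^2\rd V .
\]
Let $\zeta$ be a cut-off function for $B_{3\sigma/4}(x)$ in $B_\sigma(x)$. The field $\zeta\min\{d,L\ell\}\nabla d$ vanishes on $S$, so it is admissible and $W$ does not contribute to its first variation. Testing with it bounds the last integral by $C\ell\int_{B_\sigma(x)}(\sigma^{-1}+|\HH|)\rd\mu_V$. Summing over $\ell,\ell/2,\ell/4,\dots$ gives \eqref{N}.
\end{proof}

\begin{lemma}\label{lem:nondeg}
Suppose the pair is non-concentrating in $B$ with constant $N$. There are $\eta,C>0$, depending also on $N$, such that for every wall ball $B_\sigma(x)\subset B$:
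\begin{enumerate}
\item if $\mu_V(B_\sigma(x))\le\eta\sigma^m$, then $\mu_V(B_{\sigma/8}(x))=0$;
\item $(\|\delta V\|+\|\delta W\|)(B_{\sigma/2}(x))\le C\int_{B_\sigma(x)}(\sigma^{-1}+|\HH|)\rd\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $\mathfrak m=\mathfrak m(x,\sigma)=\sigma^{-m}\mu_V(B_\sigma(x))$. By \eqref{lower}, $d\le C\mathfrak m^{1/m}\sigma$ on $\spt\mu_V\cap B_{\sigma/2}(x)$. So \eqref{N} and H\"older's inequality give
\[
\mathfrak m(x,\sigma/2)\le C\mathfrak m^{\frac1m}\big(\mathfrak m+\mathfrak m^{1-\frac1p}\big).
\]
Since $p>m$, there is $0<\eta_1<\frac12\omega_m4^{-m}$ such that $\mathfrak m(x,\sigma)\le\eta_1$ implies $\mathfrak m(x,\sigma/2)\le\eta_1$, for every wall ball in $B$.

Let $\eta=2^{-m}\eta_1$, and suppose $q\in\Om\cap\spt\mu_V\cap B_{\sigma/8}(x)$. Then $\mathfrak m(\bar q,2^{-k}\sigma)\le\eta_1$ for $k=1$, and hence for all $k\ge1$. This contradicts \eqref{lower} when $2d(q)\le2^{-k}\sigma<4d(q)$.

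(2) Let $\varphi$ be supported in $B_{\sigma/2}(x)$, with $|\varphi|\le1$. Testing with $\min\{d/\ell,1\}\varphi$ gives
\[
|\delta V(\varphi)|\le\int_{B_\sigma(x)}|\HH|\rd\mu_V+\limsup_{\ell\to0}\ell^{-1}\mu_V\big(B_{\sigma/2}(x)\cap\{d<\ell\}\big),
\]
and \eqref{N} bounds $\|\delta V\|$. For $\varphi$ tangent to $S$, we bound $\delta W(\varphi)$ by applying $\delta U-\delta V$ to $\varphi/\cos\beta$, with $\beta$ extended constantly along normals. The normal part of a general field contributes at most $C\kappa\mu_W(B_\sigma(x))$.
\end{proof}

\subsection{Compactness}

\begin{proposition}\label{prop:cpt}
Let $(V_j,W_j)$ be wetting pairs in $B_R(0)$ for containers $\Om_j$, with $0\in S_j$, $\nu^{S_j}(0)=e_{n+1}$, $\beta_j(0)\to\theta$ and $\Lambda_j(0,R)\to0$. Suppose that their masses are bounded and that they are non-concentrating with a common constant. Then along a subsequence $V_j\to V$ and $W_j\to W$, where $(V,W)$ is a wetting pair in the half-space with angle $\theta$ and $\HH=0$. Moreover, $\spt\mu_{V_j}\to\spt\mu_V$ and $\spt\mu_j\to\spt\mu$ locally in the Hausdorff sense.
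\end{proposition}

\begin{proof}
Lemma \ref{lem:nondeg}(2) and (F1) give integral limits satisfying the parity condition. By \eqref{N}, $\mu_V$ does not charge the wall. By \eqref{flat}, the limit is stationary for tangential fields. The supports of $\mu_{V_j}$ converge by \eqref{lower} and Lemma \ref{lem:nondeg}(1). Points of $\spt\mu_{W_j}$ have density at least $\min_I\cos$, so by \eqref{mono} their limits lie in $\spt\mu$.
\end{proof}

In particular, the tangent cones of a non-concentrating pair at a point of $Z$ are wetting pairs with $V\ne0$.

\subsection{Cones of least density}

\begin{proposition}\label{prop:least}
Let $(V,W)$ be a conical wetting pair in the half-space with $\HH=0$, $V\ne0$ and $\Theta(\mu,0)\le\frac{1+c}2$. Then it is a Young cone.
\end{proposition}

\begin{proof}
Since $\frac{1+c}2<1$, Lemma \ref{lem:N} applies. Hence the tangent cones at points of $Z$ satisfy the same hypotheses. The spine $L$ has dimension at most $m-1$, because $V\ne0$. We use downward induction on $\dim L$.

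If $\dim L=m-1$, then $V$ and $W$ consist of $k_1\ge1$ and $k_2\ge0$ half-planes bounded by $L$, counted with multiplicity. The sum $k_1+k_2$ is even, and $k_1+ck_2\le1+c$. So $k_1=k_2=1$. Stationarity says that the co-normals satisfy $\n_1+c\,\n_2\perp S$, which characterizes a Young cone.

Suppose $\dim L\le m-2$. If $Z\subset L$, then $V$ is stationary in $\R^{n+1}\setminus L$. Its mass within distance $\ell$ of $L$ is locally $O(\ell^2)$, so it is stationary in $\R^{n+1}$. Testing with $\zeta(|x|)e_{n+1}$, for a decreasing cut-off function $\zeta$, gives $\int\zeta'(|x|)\,x_{n+1}|x|^{-1}\rd\mu_V=0$. This is impossible.

So there is $x\in Z\setminus L$. A tangent cone at $x$ has a larger spine, and is a Young cone by induction. Thus $\Theta(\mu,x)=\frac{1+c}2\ge\Theta(\mu,0)$, which forces $x\in L$. Hence the case $\dim L\le m-2$ does not occur.
\end{proof}

We call $(x,\sigma)$ \emph{$\ep$-admissible} if \eqref{hyp} holds with $x_0=x$ and $\rho=\sigma/\ep$.

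\begin{corollary}\label{cor:close}
If $(0,1)$ is $\ep_j$-admissible for $(V_j,W_j)$ and $\ep_j\to0$, then a subsequence converges in $\R^{n+1}$, in the sense of Proposition \ref{prop:cpt}, to a Young cone whose axis contains $0$.
\end{corollary}

\begin{proof}
By \eqref{mono}, the wall balls in any bounded set have mass ratios at most $\frac{1+c}2+o(1)$. Lemma \ref{lem:N} and Proposition \ref{prop:cpt} give a limit with $0\in Z$ and with all these ratios at most $\frac{1+c}2$. Its density at $0$ equals $\frac{1+c}2$, by Proposition \ref{prop:least} applied to a tangent cone. So the limit is itself a cone, and Proposition \ref{prop:least} applies again.
\end{proof}

\section{Allard-type regularity}\label{sec:4}

For $x\in Z$ let $\mathcal Y_x$ be the set of Young cones with angle $\beta(x)$ in the half-space $x+T_x\overline\Om$. Their axes need not contain $x$. For $\C\in\mathcal Y_x$ define the \emph{excess} by
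\[
E(x,\sigma,\C)^2=\sigma^{-m-2}\int_{B_\sigma(x)}\dist^2(\cdot,\C)\rd\mu+\Lambda(x,\sigma).
\]

\subsection{Excess decay}

\begin{proposition}\label{prop:decay}
Let $0<2\alpha<1-\frac mp$. There are $\ep,\vartheta\in(0,1)$ and $C$ with the following property. If $(x,\sigma)$ is $\ep$-admissible and $E=E(x,\sigma,\C)\le\ep$, then there is a rigid motion $g$ of $x+T_x\overline\Om$ such that
\[
\sup_{B_\sigma(x)}|g-{\rm id}|\le CE\sigma,\qquad E(x,\vartheta\sigma,g\C)\le\vartheta^\alpha E .
\]
\end{proposition}

\begin{proof}
We consider a sequence of pairs with $\ep\to0$ and $E>0$, and show that the conclusion holds along a subsequence, for fixed $\vartheta$ and $C$. The index is suppressed, also in the angle, which we may assume to converge.

Normalize $\sigma=6$. By Corollary \ref{cor:close} the pairs converge to a Young cone with axis through $x$. As $E\to0$, the cones $\C$ converge to the same cone. We flatten the wall at $x$, which moves points by $O(E^2)$, and then put $\C$ in the position of Section \ref{sec:cone}, so that $x\to0$. From now on $U=V+cW$ is the flattened varifold, and $D=\dist(\cdot,\C)$. By \eqref{flat} and $\Lambda\le E^2$,
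\begin{equation}\label{setup}
|\delta U(\varphi)|\le CE^2\|\varphi\|_{C^1},\qquad\int_{B_5}D^2\rd\mu\le CE^2,\qquad\eta:=\sup_{B_4\cap\,\spt\mu}D\to0,
\end{equation}
for all $\varphi\in C^1_c(B_5,\R^{n+1})$ tangent to the wall.

Fix $\delta>0$. By the convergence of supports, $V$ eventually vanishes near $\Pi_2\cap B_4\cap\{r\ge\delta/2\}$. So (F2) applies, before flattening, to $V$ near $\Pi_1$ and to $W$ near $\Pi_2$. In $\{|y|\le2,\ \delta\le r\le2\}$, the varifolds $V$ and $W$ are therefore multiplicity one graphs of functions $u_i(y,\rho)\in P_i^\perp$, with $\|u_i\|_{C^{1,\alpha}}\le C_\delta E$. On these graphs, $r-\rho$ is $O(E^2)$ in $C^1$, and the induced metric differs from the flat one by $O(E^2)$. Here the $O$-constants may depend on $\delta$; the constants $C$ below do not.

Along a subsequence, $u_i/E\to v_i$ in $C^1_{\rm loc}$ on $\{|y|<2,\ 0<\rho<2\}$. Each $v_i$ is harmonic, by \eqref{setup} applied to fields supported near one half-plane.

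\medskip
\noindent{\bf Step 1. We show that}
\begin{equation}\label{step1}
\int_{B_3}|P^\perp\xi|^2\rd U\le CE^2 .
\end{equation}
Let $\chi_i(\xi)$ be smooth and $0$-homogeneous, equal to $1$ near $\n_1$ for $i=1$ and near $\n_2$ for $i=2$. We take its support in so small a cone that $D=|P_i^\perp x|$ there, and that $\chi_1=0$ near the wall. Let $\psi$ be a cut-off function for $B_3$ in $B_4$, and put $\phi_i=\psi r\chi_i$. The field $\phi_i^2P_i^\perp x$ is $C^1$ and tangent to the wall, and
\[
\dv_P(\phi_i^2P_i^\perp x)\ge\tfrac12\phi_i^2|P-P_i|^2-C\phi_i|P-P_i|D .
\]
By \eqref{setup}, $\int\phi_i^2|P-P_i|^2\rd U\le CE^2$. Where $\chi_i=1$ we have $|P^\perp\xi|\le D+r|P-P_i|$. Where neither $\chi_i$ equals $1$ we have $r\le CD$. This proves \eqref{step1}.

\medskip
\noindent{\bf Step 2. We bound the energy near the axis from above.}

Let $\tau^2=\sum_k|P^\perp e_{y_k}|^2$. Choose a cut-off function $\zeta(y)$ for $\{|y|\le1\}$ in $\{|y|<2\}$, and a cut-off function $\chi(r)$ for $[0,1]$ in $[0,2)$. The field $\zeta^2\chi\,\xi$ is tangent to the wall, and
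\[
\dv_P(\zeta^2\chi\,\xi)=\zeta^2(r\chi)'+\zeta^2\chi\tau^2-\zeta^2\frac{\chi'}r|P^\perp\xi|^2-2\zeta\chi\langle P^\perp\nabla\zeta,P^\perp\xi\rangle .
\]
Since $|P^\perp\nabla\zeta|\le C\tau$, Step 1 gives $\int\zeta^2\big((r\chi)'+\frac12\chi\tau^2\big)\rd U\le CE^2$. On the two graphs,
\[
\int_{\{r\ge1\}}\zeta^2(r\chi)'\rd\mu=-(1+c)\int\zeta^2\rd y+O(E^2).
\]
Therefore
\begin{equation}\label{step2}
\int_{\{r<1\}}\zeta^2\big(1+\tfrac12\tau^2\big)\rd U\le(1+c)\int\zeta^2\rd y+CE^2 .
\end{equation}

\medskip
\noindent{\bf Step 3. We bound the energy of each slice from below.}

Let $J$ be the Jacobian of the projection $y$ on the tangent planes of $U$. Then $1-\tau^2\le J\le1$. By the coarea formula, $J\mu\llcorner\{r<1\}=\int\mu_y\rd y$, where $\mu_y$ is the length measure of the slice, weighted by $a$ and by the multiplicity.

The graphs cross $\{r=1\}$ in this slice at two points $q_1,q_2$, and $\langle q_1-q_2,\n_1\rangle\ge1+c-C_0E^2$. By the parity condition, for almost every $y$ the part of the slice with odd multiplicity is a $1$-chain mod $2$ of finite mass with boundary $q_1+q_2$. It therefore contains a simple arc $\gamma:[0,l]\to\spt\mu$ from $q_2$ to $q_1$, which we parametrize by arc length.

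Put $\n=\n_1$ where $\gamma$ is off the wall, and $\n=e_t$ where it is on the wall. At almost every time of the second kind, $\gamma'$ is horizontal. In both cases
\begin{equation}\label{calib}
a-\langle\gamma',\n_1\rangle=\tfrac a2|\gamma'-\n|^2 .
\end{equation}
Write $|\mu_y|$ for the total mass, and define $e(y)=|\mu_y|-(1+c)+(C_0+1)E^2$. Integrating \eqref{calib} gives
\begin{equation}\label{slice}
E^2+\int_0^l\tfrac a2|\gamma'-\n|^2+\big|\mu_y-a\Hd^1\llcorner\gamma\big|\le e(y).
\end{equation}
In particular $e\ge0$, and \eqref{step2} yields
\begin{equation}\label{energy}
\int_{\{|y|<1\}}e\rd y+\int_{\{|y|<1,\,r<1\}}\tau^2\rd U\le CE^2 .
\end{equation}
We draw three consequences. Let $Q=\{|y|<1,\ 0<\rho<\frac12\}$.

\smallskip
(a) \emph{$\|v_i\|_{W^{1,2}(Q)}\le C$.} In $\{\delta\le r\le1\}$ the slice consists of two arcs, which are the two ends of $\gamma$. So \eqref{slice} bounds the $L^2$-norm of $\partial_\rho u_i$. Also $|D_yu_i|\le C\tau$ and $|u_i|=D$. Now use \eqref{setup} and \eqref{energy}, and let $\delta\to0$.

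\smallskip
(b) \emph{The $z$-components of $v_1$ and $v_2$ have the same trace on $\{\rho=0\}$.} Let $\gamma_\delta$ be the subarc of $\gamma$ in $\{r\le\delta\}$. By \eqref{calib} and \eqref{slice}, its length is at most $C(\delta+e)$. The vector $\n$ has no $z$-component, and $|z|\le\eta$. So the values of $z$ at the ends of $\gamma_\delta$ have squared distance at most
\[
\min\{C(\delta+e)e,\,4\eta^2\}\le C(\delta+\eta)e .
\]
Integrate in $y$, divide by $E^2$, pass to the limit, and let $\delta\to0$.

\smallskip
(c) \emph{The excess does not concentrate at the axis:}
\begin{equation}\label{nonconc}
\int_{\{|y|<1,\,r<\delta\}}D^2\rd\mu\le C(\delta+\eta^2)E^2 .
\end{equation}
We first show that $D^2\le Ce$ on $\gamma$. We may assume $e\le1$, so that $l\le C$. Let $l_0$ be the last time at which $\gamma$ is on the wall, and let $A\subset[0,l_0]$ be the set of times at which it is off the wall. The height vanishes at $0$ and at $l_0$, so $\int_A\langle\gamma',e_h\rangle=0$. Hence
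\[
s|A|\le\int_A|\gamma'-\n_1|\le(2e|A|)^{1/2},
\]
and $|A|\le Ce$. It follows that
\[
\int_0^{l_0}|\gamma'-e_t|^2+\int_{l_0}^l|\gamma'-\n_1|^2\le Ce .
\]
Thus $\gamma$ stays within $C\sqrt e$ of the two rays from $\gamma(l_0)$ with directions $\n_1,\n_2$. Moreover,
\[
|P_1^\perp\gamma(l_0)|\le|P_1^\perp q_1|+C\sqrt e\le C\sqrt e .
\]
On the wall $|P_1^\perp x|\ge sr$, so $\gamma(l_0)$ is within $C\sqrt e$ of the axis. This proves $D^2\le Ce$ on $\gamma$.

Using also $D\le\eta$, the length bound for $\gamma_\delta$, and \eqref{slice}, we get $\int_{\{r<\delta\}}D^2\rd\mu_y\le C(\delta+\eta^2)e$. Since $1-J\le\tau^2$, \eqref{energy} gives \eqref{nonconc}.

\medskip
\noindent{\bf Step 4. We derive the linearized Young's law.}

Let $b$ be a horizontal unit vector orthogonal to the axis. Let $\phi(y,\rho)$ be smooth, compactly supported in $\{|y|<1,\ 0\le\rho<\frac12\}$, and independent of $\rho$ near $\rho=0$. We test with $\varphi=\phi(y,r)b$ and take $\delta$ small.

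In $\{r<\delta\}$ we have $|\dv_P\varphi|=|\langle P^\perp\nabla_y\phi,b\rangle|\le\tau\sup|D\phi|$. Eventually $\mu(\{|y|<1,\,r<\delta\})\le C\delta$. By \eqref{energy}, this region contributes at most $C\sqrt\delta\,E\sup|D\phi|$. On the $i$-th graph,
\[
\dv_P\varphi=\partial_\rho\phi\,\langle b,\n_i\rangle+D\phi\cdot D\langle b,u_i\rangle+O(E^2).
\]
The first terms cancel after integration, because $\langle b,\n_1+c\,\n_2\rangle=0$. Dividing by $E$, passing to the limit and letting $\delta\to0$, we obtain
\begin{equation}\label{neumann}
\int_QD\phi\cdot D\langle b,v_1+cv_2\rangle=0 .
\end{equation}
By (a) and approximation, this holds without the restriction on $\phi$ near $\rho=0$.

Write $v_1=w\,(se_t-ce_h)+z_1$ and $v_2=z_2$, where $z_i$ takes values in the $z$-space. Here $v_2$ has no vertical component, as $W$ lies in the wall. By \eqref{neumann}, $w$ and $z_1+cz_2$ satisfy the Neumann condition on $\{\rho=0\}$. By (b), $z_1-z_2$ satisfies the Dirichlet condition. So all three extend harmonically by reflection, with $C^2$-norms at most $C$ in $B_{1/4}$.

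\medskip
\noindent{\bf Step 5. We choose the new cone.}

By these boundary conditions, the affine Taylor polynomials of $w,z_1,z_2$ at $0$ have the form
\[
w_0+\lambda\cdot y,\qquad b_0+My+c\rho\,b_1,\qquad b_0+My-\rho\,b_1,
\]
with coefficients bounded by $C$. Choose a horizontal Killing field $K$, with bounded coefficients, whose $t$- and $z$-components on $\{z=0\}$ are $s^{-1}(w_0+\lambda\cdot y)$ and $b_0+My+tb_1$. Since $t=c\rho$ on $\Pi_1$ and $t=-\rho$ on $\Pi_2$, the normal part of $K$ along $\Pi_i$ is the Taylor polynomial of $v_i$.

Let $g$ be the flow of $K$ at time $E$. In $\{r<\delta\}$ we use $\dist(\cdot,g\C)\le D+CE$ and \eqref{nonconc}. In $\{r\ge\delta\}$ we use the convergence $u_i/E\to v_i$. Letting $\delta\to0$, we find for small $\vartheta$
\[
\limsup E^{-2}\int_{B_{7\vartheta}}\dist^2(\cdot,g\C)\rd\mu\le C\vartheta^{m+4}.
\]
Undoing the flattening gives
\[
E(x,6\vartheta,g\C)^2\le\big(C\vartheta^2+\vartheta^{1-m/p}+o(1)\big)E^2 .
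\]
It remains to fix $\vartheta$ with $C\vartheta^2+\vartheta^{1-m/p}<\vartheta^{2\alpha}$.
\end{proof}

\subsection{Proof of the regularity theorem}

\begin{proof}[Proof of Theorem \ref{thm:allard}]
Rescale so that $\sqrt\ep\,\rho=1$. Below, $\ep'$ denotes quantities which tend to $0$ with $\ep$. By \eqref{mono}, $(x,\sigma)$ is $\ep'$-admissible for all $x\in Z\cap B_1(x_0)$ and all $\sigma\le1$. By Corollary \ref{cor:close}, some cone in $\mathcal Y_x$ has excess at most $\ep'$ at scale $1$.

We iterate Proposition \ref{prop:decay}. The rigid motions obey geometrically decaying bounds, so their compositions converge. We obtain $\C_x\in\mathcal Y_x$ with
\[
E(x,\sigma,\C_x)\le\ep'\sigma^\alpha\qquad\text{for all }\sigma\le1 .
\]
Every blow-up at $x$ is a Young cone contained in the blow-up of $\C_x$. So $x$ lies on the axis $L_x$ of $\C_x$, and $\C_x$ is the unique tangent cone. As at the start of the proof of Proposition \ref{prop:decay}, (F2) now gives:
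\begin{itemize}
\item[$(*)$] In $B_{\sigma/2}(x)\cap\{\dist(\cdot,L_x)>\sigma/100\}$, the varifolds $V$ and $W$ are multiplicity one graphs over the two half-planes of $\C_x$, with scale invariant $C^{1,\alpha}$-norms at most $\ep'\sigma^\alpha$.
\end{itemize}

Let $x,x'\in Z\cap B_{1/20}(x_0)$, and compare the two descriptions $(*)$ at $\sigma=10|x-x'|$. The directions of the corresponding half-planes differ by at most $\ep'|x-x'|^\alpha$. Since the two planes of a Young cone meet at a definite angle, the same bound holds for the directions of the axes, and
\[
\dist(x',L_x)\le\ep'|x-x'|^{1+\alpha}.
\]
Hence near $x_0$ the projection $y$ onto $L_{x_0}$ is injective on $Z$. Almost every slice $\{y={\rm const}\}$ near $x_0$ meets $Z$, namely at the point where the arc $\gamma$ of Step 3 leaves the wall for the last time. As $Z$ is closed, every such slice meets it. Thus $Z$ is a $C^{1,\alpha}$-graph over a ball of definite radius in $L_{x_0}$.

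The slice through $x\in Z$ is almost orthogonal to $L_x$. By $(*)$ at all scales, it meets each of $\spt\mu_V$ and $\spt\mu_W$ in a single arc. That arc starts at $x$ and is almost parallel to the corresponding co-normal of $\C_{x_0}$. So each support is a graph over a domain in one of the planes of $\C_{x_0}$, bounded by the projection of $Z$.

The tangent planes are $\alpha$-H\"older continuous up to $Z$. Indeed, two points which are close compared with their distance to $Z$ lie in one of the graphs $(*)$. For any other two points, compare each tangent plane with the cone at the contact point in the same slice. Finally, \eqref{young} holds because each $\C_x$ is a Young cone. The neighborhood obtained has a definite radius, so it contains $B_{\ep\rho}(x_0)=B_{\sqrt\ep}(x_0)$.
\end{proof}

\section{Regularity of minimizers}\label{sec:5}

\subsection{Blow-up at contact points}
In this subsection the coefficients are $\mathbb Z_2$ or $\mathbb Z$. We shall use a simple observation: if a minimizing chain is a sum of cycles $T_1+T_2$ with $\|T\|=\|T_1\|+\|T_2\|$, then both summands are minimizing.

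\begin{lemma}\label{lem:min}
A minimizing chain induces a wetting pair, with $\HH=0$ in $\Om$ and $\HH=\nabla\log\cos\beta$ on $S$. This pair is non-concentrating in small wall balls, with $N=N(m,n,I)$.
\end{lemma}

\begin{proof}
The first statement is the first variation of $\F$ along flows of tangential fields, which preserve $\Om$ and $S$.

For the second we may assume that $\ell/\sigma$ is small. Let $\zeta$ be a cut-off function for $B_{\sigma/2}(x)$ in $B_{3\sigma/4}(x)$, and put
\[
f={\rm id}-\min\{d,\ell\zeta\}\nabla d .
\]
This Lipschitz map fixes $S$ and is homotopic to the identity in $\overline\Om$. On $\{d>\ell\zeta\}$ its Jacobian is at most $1+C\ell/\sigma$. On $\{d\le\ell\zeta\}$ it is the nearest point projection. There the same Jacobian bound holds, and the weight drops to at most $\bar c=\max_I\cos<1$. So $\F(T)\le\F(f_\#T)$ gives
\[
(1-\bar c)\,\mu_V(\{d\le\ell\zeta\})\le C\ell\sigma^{-1}\mu_V(B_\sigma(x)).\qedhere
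\]
\end{proof}

\begin{lemma}\label{lem:blow}
Let $T$ be minimizing and $x\in Z$. Every blow-up sequence at $x$ subconverges to a minimizing chain $T_\infty$ in the half-space. The associated pairs converge to that of $T_\infty$, which is a cone with $V\ne0$.
\end{lemma}

\begin{proof}
The masses are locally bounded by \eqref{mono}. After flattening, the rescaled chains minimize the constant angle energy in the half-space up to a factor $1+o(1)$. This energy is comparable to mass. It is lower semicontinuous, because $a$ is. Filling chains can be retracted into the half-space without increasing mass. These are the only properties used in the cut-and-paste proof of compactness for minimizers \cite[Theorem 34.5]{Sim83}. That proof gives a minimizing limit $T_\infty$ and the convergence $\mu_j\to a\|T_\infty\|$.

By Lemma \ref{lem:min} and Proposition \ref{prop:cpt}, the pairs converge to a conical wetting pair with $V\ne0$. It is rectifiable, so it is determined by its weight $a\|T_\infty\|$.
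\end{proof}

If a minimizing chain is a product $T'\times L$ with a horizontal subspace $L$, then $T'$ is minimizing. Indeed, a better competitor used over a ball of radius $R$ in $L$ would save order $R^{\dim L}$, while closing it up costs order $R^{\dim L-1}$.

We also use the stratification theorem \cite{Whi97} for the density on $S$. It says that the points of $Z$ at which all tangent cones have spines of dimension at most $k$ form a set of Hausdorff dimension at most $k$.

\begin{proposition}\label{prop:strata}
Let $T$ be minimizing. Outside a set of dimension at most $m-2$, every $x\in Z$ has a tangent cone which, in suitable coordinates, is
\[
V=k|\Pi_1|,\qquad W=k|\Pi_2|+k'|P_2|,\qquad k\ge1,\quad k'\ge0 .
\]
If $(k,k')=(1,0)$, then $x$ is regular. For coefficients in $\mathbb Z_2$ this is always the case.
\end{proposition}

\begin{proof}
Outside such a set there is a tangent cone with an $(m-1)$-dimensional spine $L$. By the constancy theorem it is $T'\times L$, where $T'$ is a minimizing sum of finitely many rays. At least one ray lies off the wall.

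For integer coefficients, the rays are incoming or outgoing, in equal numbers. Any incoming and any outgoing ray together form a minimizing path. Two rays off the wall never do so, since the corner can be cut. Moreover, the two directions of a minimizing path, weighted by $a$, have a vertical sum.

Say that an outgoing ray is off the wall. Then all incoming rays lie in the wall and have one and the same direction $\n_2$. Each outgoing ray then has direction $-\n_2$ or $-c\,\n_2+se_h$. This is the stated form.

Mod $2$, the rays are distinct, their number is even, and any two form a minimizing path. The same argument leaves one ray off the wall and one in it.

If $(k,k')=(1,0)$, then $\Theta(\mu,x)=\frac{1+\cos\beta(x)}2$, and Theorem \ref{thm:allard} applies at small scales.
\end{proof}

\subsection{Higher regularity}

\begin{lemma}\label{lem:smooth}
Let $S$ and $\beta$ be smooth. At a regular contact point of a minimizer, $\Sigma$ and $\Sigma'$ are smooth up to the boundary.
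\end{lemma}

\begin{proof}
We use the hodograph and reflection device of \cite{KNS}. Take smooth coordinates $(y,t,z,h)$ which flatten $S$, are isometric at the given point, and put the tangent cone in standard position. With $\lambda=1+\cot\theta$, parametrize $\Sigma$ and $\Sigma'$ over one half-ball $\{h\ge0\}$ by
\[
(y,h)\mapsto(y,f,g_1,h),\qquad(y,h)\mapsto(y,f-\lambda h,g_2,0).
\]
Here $\mathbf u=(f,g_1,g_2)$ is $C^{1,\alpha}$, and $g_1=g_2$ on $\{h=0\}$. Subject only to this linear boundary constraint, $\mathbf u$ is a critical point of $\F=\int F(y,h,\mathbf u,D\mathbf u)$, where $F$ is smooth.

At the origin $Dg_1=Dg_2=0$, and the integrand there has the form
\[
\sqrt{1+|Df|^2}+c(\lambda-\partial_hf)+Q_1(Dg_1)+Q_2(Dg_2)+O(|Dg|^4),
\]
where $Q_1,Q_2$ are positive definite quadratic forms depending on $Df$. So the Hessian of $F$ in $D\mathbf u$ is positive definite near the origin. The Euler--Lagrange system is therefore strongly elliptic. It has a Dirichlet condition for $g_1-g_2$, and natural boundary conditions for $f$ and $g_1+g_2$. Tangential difference quotients and Schauder estimates \cite[Chapter 6]{Mrr} show that its $C^{1,\alpha}$-solutions are smooth.
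\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, except for \rm(ii)]
Existence follows from the compactness theorem for chains mod $2$, since $\F$ is lower semicontinuous and comparable to mass.

Away from $Z$, the chain is locally area-minimizing, either in $\Om$ or in $S$ with its metric multiplied by $(\cos\beta)^{2/m}$. So (i) follows from (F3), Proposition \ref{prop:strata} and Lemma \ref{lem:smooth}.

For (iii), note that $V$ is stationary away from $Z$. By Lemma \ref{lem:nondeg}(2) and \eqref{mono}, locally $\|\delta V\|(B_\sigma(x))\le C\sigma^{m-1}$ for $x\in Z$, with $C$ depending on $T$. Hence $\|\delta V\|$ is a Radon measure, and it does not charge the $\Hd^{m-1}$-null set $Z_{\rm sing}$. Near regular points, the divergence theorem gives the stated formula and $\|\delta V\|=\Hd^{m-1}\llcorner Z$.
\end{proof}

\begin{example}[Minimizers which touch the wall]\label{ex:contact}
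Let $\Delta\subset S$ be a small, almost flat $m$-disk. Push $\partial\Delta$ into $\Om$ by a distance much smaller than its diameter, and minimize $\F$ with this boundary. By projection, every competitor has mass at least $(1-o(1))\Hd^m(\Delta)$. The disk together with a thin collar has energy $(\cos\beta+o(1))\Hd^m(\Delta)$. So the minimizer has a non-zero film. If $Z$ were empty, this film would be a cycle and could be deleted. Hence $Z\ne\emptyset$.
\end{example}

\section{Classification of two-dimensional cones}\label{sec:6}

In this section all chains are mod $2$. Two planes are called orthogonal if every vector of one is orthogonal to every vector of the other. Morgan \cite{Mor} proved that a union of two distinct $2$-planes through a point is area-minimizing mod $2$ only if they are orthogonal.

\begin{proposition}\label{prop:class}
A two-dimensional cone in the half-space with $V\ne0$ is minimizing if and only if it has the form
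\[
\C+L_1+\dots+L_k,\qquad k\ge0,
\]
where $\C$ is a Young cone with axis through $0$, the $L_i$ are horizontal $2$-planes, and $P_2,L_1,\dots,L_k$ are mutually orthogonal. The product of such a cone with a horizontal factor $\R^{m-2}$ is also minimizing.
\end{proposition}

\begin{proof}
{\bf Step 1. A minimizing cone is a sum of Young cones and horizontal planes.}

By Theorem \ref{thm:main}(i) and dilation invariance, the cone is regular outside $0$. Its link is a finite disjoint union of simple closed curves, made of arcs of great circles. A component contained in the wall is a great circle.

Any other component contains a semicircle off the wall, with end points $\pm q$ and midpoint $c\,b+se_h$, where $b\perp q$ is a horizontal unit vector. By Young's law, the curve continues from $q$ inside the wall, along the semicircle through $-b$. Suppose it left the wall before reaching $-q$. By Young's law again, the new sheet would lie over the same plane ${\rm span}(q,b)$. The two sheets would be the positive parts of the graphs $h=\tan\theta\,\langle\cdot,b\rangle$ and $h=\tan\theta\,\langle\cdot,b'\rangle$, for a unit vector $b'\ne\pm b$. These cross above $b+b'$, contradicting regularity. So the component is the link of a Young cone.

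\medskip
\noindent{\bf Step 2. The sheets can be translated.}

Let $T_1,T_2$ be two of the sheets, so that $T_1+T_2$ is minimizing. Let $T_2^b$ be the translate of $T_2$ by a horizontal vector $b$. We claim that no compact modification $T_1+T_2^b+\partial R$ has less energy than $\F(T_1)+\F(T_2^b)$, in a ball containing $\spt R$.

Let $f(x)=x+\phi(x)b$, where $\phi$ is a logarithmic cut-off function equal to $1$ on a much larger ball. Since $T_2$ is two-dimensional, both $\sup|\nabla\phi|$ and $\int|\nabla\phi|^2\rd\|T_2\|$ can be made arbitrarily small. The map $f$ preserves heights and $T_2$ is stationary. So $f$ increases the energy of $T_2$ by at most $C|b|^2\int|\nabla\phi|^2\rd\|T_2\|$. If the claim failed, $T_1+f_\#T_2+\partial R$ would have less energy than $T_1+T_2$, a contradiction.

\medskip
\noindent{\bf Step 3. Necessity.}

Choose $b$ so that the films of $T_1$ and $T_2^b$ meet at a point interior to both. Near this point we see two planes in the wall. By Step 2 they are distinct and their union is area-minimizing. By Morgan's theorem they are orthogonal.

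Suppose both sheets were Young cones, with co-normals $\n_1$ and $\n_1'$. The horizontal vector $b=\n_1-\n_1'$ makes them meet off the wall. In the same way we get $\n_1\perp\n_1'$. But their horizontal parts are orthogonal, so $\langle\n_1,\n_1'\rangle=s^2\ne0$. Hence there is exactly one Young cone.

\medskip
\noindent{\bf Step 4. Sufficiency.}

Let $T$ be the product of such a cone with $\R^{m-2}$, restricted to a ball. Let $\pi_0$ and $\pi_i$ be the orthogonal projections onto $P_1\times\R^{m-2}$ and $L_i\times\R^{m-2}$. By Wirtinger's inequality, their Jacobians on any $m$-plane sum to at most $1$. The same is true with $P_2$ in place of $P_1$. On a horizontal plane, the Jacobian of $\pi_0$ is $c$ times that of the projection onto $P_2\times\R^{m-2}$. Therefore
\[
J\pi_0+c\sum_{i\ge1}J\pi_i\le a
\]
almost everywhere on every chain, with equality on $T$.

If $\partial T'=\partial T$, then $\pi_{i\#}T'=\pi_{i\#}T$ by the constancy theorem. Each $\pi_i$ is injective on its own sheet and maps the other sheets to null sets. Hence
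\[
\F(T')\ge\mathbf M(\pi_{0\#}T)+c\sum_{i\ge1}\mathbf M(\pi_{i\#}T)=\F(T).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\rm(ii)]
Outside a set of dimension at most $m-3$, which is empty if $m=2$, every contact point has a tangent cone $T'\times\R^{m-2}$. Here $T'$ is a minimizing two-dimensional cone in a half-space whose wall has dimension $n-m+2$. If $n\le m+1$, this wall does not contain two orthogonal planes. So $T'$ is a Young cone, and the point is regular by Theorem \ref{thm:allard}.

If $n\ge m+2$, the minimizer $(\C+L_1)\times\R^{m-2}$ has $Z_{\rm sing}=\{0\}\times\R^{m-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2d}]
Let $x\in Z$. Every tangent cone at $x$ is as in Proposition \ref{prop:class}, and $k$ is determined by $\Theta(\mu,x)$. The links of its sheets are at mutual distance $\sqrt2$.

By the convergence of supports, for all small $\sigma$ the set $\spt T\cap B_{4\sigma}(x)\setminus B_\sigma(x)$ splits into $k+1$ separated pieces, one near each sheet of some tangent cone. These splittings agree on overlapping annuli. So in a punctured ball around $x$ we have $T=T_0+\dots+T_k$, where the $T_i$ are cycles with disjoint supports. They are cycles in the whole ball, since a flat $1$-chain supported at a point vanishes. Hence each $T_i$ is minimizing.

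The tangent cones of $T_0$ at $x$ are Young cones. By Theorem \ref{thm:allard} and Lemma \ref{lem:smooth}, $x$ is a smooth regular contact point of $T_0$. For $i\ge1$, the tangent cones of $T_i$ are horizontal planes of multiplicity one. By Lemma \ref{lem:blow}, $x$ is not a contact point of $T_i$. So $T_i$ lies in $S$ near $x$, and it is a smooth disk by (F2) and elliptic regularity. In particular $V$ and $Z$ coincide near $x$ with those of $T_0$, and all the assertions follow.
\end{proof}

\begin{thebibliography}{99}
\bibitem{All} W.~K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.
\bibitem{Cav} E. Cavallotto, \emph{Existence and regularity results for minimal sets; Plateau problem}, Ph.D. thesis, Universit\'e Paris-Saclay, 2018.
\bibitem{CEL} O. Chodosh, N. Edelen and C. Li, \emph{Improved regularity for minimizing capillary hypersurfaces}, Ars Inven. Anal. (2025), Paper No. 2.
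\bibitem{DeM} L. De Masi, \emph{Rectifiability of the free boundary for varifolds}, Indiana Univ. Math. J. 70 (2021), 2603--2651.
\bibitem{DEGL} L. De Masi, N. Edelen, C. Gasparetto and C. Li, \emph{Regularity of minimal surfaces with capillary boundary conditions}, arXiv:2405.20796.
\bibitem{DPM} G. De Philippis and F. Maggi, \emph{Regularity of free boundaries in anisotropic capillarity problems and the validity of Young's law}, Arch. Ration. Mech. Anal. 216 (2015), 473--568.
\bibitem{Fed69} H. Federer, \emph{Geometric measure theory}, Springer, 1969.
\bibitem{Fed70} H. Federer, \emph{The singular sets of area minimizing rectifiable currents with codimension one and of area minimizing flat chains modulo two with arbitrary codimension}, Bull. Amer. Math. Soc. 76 (1970), 767--771.
\bibitem{GZ} R. Gao and M. Zhu, \emph{Existence of disks with prescribed mean curvature and contact angle in arbitrary codimension}, arXiv:2609.28410.
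\bibitem{GJ} M. Gr\"uter and J. Jost, \emph{Allard type regularity results for varifolds with free boundaries}, Ann. Scuola Norm. Sup. Pisa 13 (1986), 129--169.
\bibitem{KNS} D. Kinderlehrer, L. Nirenberg and J. Spruck, \emph{Regularity in elliptic free boundary problems I}, J. Analyse Math. 34 (1978), 86--119.
\bibitem{Mor} F. Morgan, \emph{On the singular structure of two-dimensional area minimizing surfaces in $\R^n$}, Math. Ann. 261 (1982), 101--110.
\bibitem{Mrr} C.~B. Morrey, \emph{Multiple integrals in the calculus of variations}, Springer, 1966.
\bibitem{Sim83} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.
\bibitem{Sim93} L. Simon, \emph{Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. 38 (1993), 585--652.
\bibitem{Tay} J.~E. Taylor, \emph{Boundary regularity for solutions to various capillarity and free boundary problems}, Comm. Partial Differential Equations 2 (1977), 323--357.
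\bibitem{Wan} Gaoming Wang, \emph{Allard-type regularity for varifolds with prescribed contact angle}, preprint, 2024.
\bibitem{WZ26} Gaoming Wang and X. Zhang, \emph{Regularity of stable capillary minimal hypersurfaces}, arXiv:2605.20964.
\bibitem{WZ25} Guofang Wang and X. Zhang, \emph{Varifolds with capillary boundary}, arXiv:2503.19052.
\bibitem{Whi97} B. White, \emph{Stratification of minimal surfaces, mean curvature flows, and harmonic maps}, J. Reine Angew. Math. 488 (1997), 1--35.
\bibitem{Whi09} B. White, \emph{Currents and flat chains associated to varifolds, with an application to mean curvature flow}, Duke Math. J. 148 (2009), 41--62.
\end{thebibliography}

\end{document}
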